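\documentclass[11pt,leqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}

\title{Self-similar Decay of Annihilating Hard Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the space-homogeneous Boltzmann equation for ballistic annihilation, which describes hard spheres that disappear when they meet. We prove in every dimension the scaling behaviour predicted by Ben-Naim, Redner and Leyvraz in 1993. We classify the isotropic self-similar profiles, determine their domains of attraction among isotropic data, and obtain the decay law of the density and the optimal rate of convergence. We then show that every bounded, centrally symmetric datum which is continuous and positive at its centre becomes isotropic and converges to one universal profile. Finally, for three-dimensional spheres which annihilate with probability $\alpha$ and otherwise rebound, we construct a profile for every $\alpha\in(0,1)$. Earlier results required $\alpha$ to be small. The proofs rest on self-similar variables driven by the density of the solution itself.
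\end{abstract}

\section{Introduction}

Ballistic annihilation is a basic model of a reaction limited by free flight. Particles move along straight lines, and two particles which touch are both removed. Fast particles find a partner sooner than slow ones, so the gas cools as it empties, although no particle ever changes its velocity. In a variant studied by F. Coppex, M. Droz and E. Trizac \cite{CDT}, a pair is removed with probability $\alpha\in(0,1]$ and collides elastically otherwise.

For a homogeneous gas of hard spheres, the velocity distribution $f=f(t,v)$, $v\in\R^d$, obeys
\begin{equation}\label{alpha}
\partial_t f=(1-\alpha)\,Q^+(f,f)-f\,U_f,\qquad U_f(v):=\int_{\R^d}|v-w|\,f(dw),
\end{equation}
where $Q^+$ is the gain term of the elastic Boltzmann operator. In dimension $3$,
\begin{equation}\label{gain}
\langle Q^+(f,f),\varphi\rangle=\frac1{4\pi}\iiint_{\R^3\times\R^3\times\mathbb S^2}|v-w|\,\varphi\Big(\frac{v+w}2+\frac{|v-w|}2\sigma\Big)\,d\sigma\,f(dv)f(dw).
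\end{equation}
Our main subject is the original model $\alpha=1$:
\begin{equation}\label{pure}
\partial_t f=-f\,U_f,\qquad f(0)=f_{in}.
\end{equation}
Its derivation from particles is discussed by J. Piasecki, E. Trizac and M. Droz \cite{PTD} and, rigorously, by K. Matthies and F. Theil \cite{MT}.

Let $n(t)$ be the total mass of $f(t)$. For a probability measure $g$, set
\[
M_k(g):=\int|v|^k\,g(dv),\qquad \nu(g):=\iint|v-w|\,g(dv)\,g(dw).
\]
Integrating \eqref{pure} gives
\begin{equation}\label{mass}
n'=-n^2\,\nu(f/n).
\end{equation}
If the density decays like $t^{-\xi}$, the typical speed should therefore decay like $t^{\xi-1}$. However, no conservation law is available to fix $\xi$.

E. Ben-Naim, S. Redner and F. Leyvraz \cite{BRL} predicted that symmetric solutions become self-similar, with a profile and an exponent $\xi$ which depend only on $d$ and on the power of $|v|$ describing $f_{in}$ near the origin. Taking this \emph{scaling hypothesis} for granted, P.L. Krapivsky and C. Sire \cite{KS} computed $\xi\approx0.7695$ for $d=1$ and $f_{in}(0)>0$, and found $1-\xi\sim(1-2^{-1/2})/d$ in large dimension. Approximate profiles and simulations in higher dimensions can be found in \cite{T,PTD}.

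The mathematical theory has so far concerned gases close to the elastic one. V. Bagland and B. Lods proved that \eqref{alpha} has a self-similar profile when $\alpha$ is below an explicit threshold \cite{BL1}, and that it is unique when $\alpha$ is small \cite{BL2}. With R. Alonso, they showed that it attracts the solutions, again for small $\alpha$ and with no symmetry assumption \cite{ABL}. The last two works are perturbative around the Maxwellian, and rely on the relaxation produced by elastic collisions. This mechanism is absent from \eqref{pure}, for which the scaling hypothesis has, to our knowledge, remained open.

Our starting point is an idea of T. Rey \cite{Rey}. He considered a granular gas whose hard sphere operator is multiplied by a factor depending on the solution, and he dilated the velocities by a function $V(t)$ whose \emph{derivative} is this factor. The result is an autonomous equation with a constant drift. The normalized distribution $f/n$ solves an equation of the same type, the factor being $n(t)$. We accordingly set
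\begin{equation}\label{clock}
V(t):=\int_0^t n(\tau)\,d\tau .
\end{equation}
This choice involves no unknown exponent. Moreover, in these variables the isotropic dynamics turns out to preserve an order and to contract a distance.

\subsection{Functional Framework and Main Results}

Throughout, $f_{in}\neq0$ is a nonnegative measure with finite mass and energy. A measure is \emph{even} if it is invariant under $v\mapsto-v$, and \emph{isotropic} if it is invariant under $O(d)$. We write $D_kg$ for the image of $g$ under $v\mapsto kv$, and $B_r$ for the closed ball of radius $r$ centred at $0$. Radial functions are also viewed as functions of $r=|v|$, and a prime then denotes the right derivative.

\begin{definition}
A solution to \eqref{pure} is a family $f(t)=e^{-\Phi(t,\cdot)}f_{in}$ such that $\Phi(t,v)=\int_0^tU_{f(\tau)}(v)\,d\tau$. The associated \emph{rescaled solution} is the family of probability measures
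\[
g(s):=D_s\big(f(t)/n(t)\big),\qquad s=V(t).
\]
\end{definition}

The map $\Phi\mapsto U_{e^{-\Phi}f_{in}}$ is globally Lipschitz on nonnegative functions, for the norm $\sup|\Phi(v)|/(1+|v|)$. By Picard iteration there is a unique global solution, and it keeps the symmetries of $f_{in}$.

\begin{definition}
A \emph{self-similar profile} is a probability measure $G\ne\delta_0$ with $M_1(G)<\infty$ which solves, in the sense of distributions,
\begin{equation}\label{profile}
\nabla\cdot(yG)+\big(U_G-\alpha\,\nu(G)\big)G=(1-\alpha)\,Q^+(G,G).
\end{equation}
\end{definition}

A profile yields the solution $nV^dG(Vv)$ to \eqref{alpha}, where $V'=n=V^{-\alpha\nu(G)}$. Our first result proves the scaling hypothesis for isotropic gases.

\begin{theorem}\label{thmIso}
Let $\alpha=1$ and $d\ge1$.
\begin{enumerate}[label=(\roman*)]
\item \emph{Profiles.} For each $\beta>0$ there is exactly one isotropic profile $G_\beta$ with $\nu(G_\beta)-M_1(G_\beta)=\beta$, and there are no other isotropic profiles. Its density is proportional to $|y|^{\beta-d}e^{-\Psi_\beta(y)}$, where $\Psi_\beta$ is convex and grows linearly. The exponent $\xi_\beta:=\nu(G_\beta)/(1+\nu(G_\beta))$ satisfies
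\begin{equation}\label{bounds}
1-\frac1{c_d}\le\beta\,\frac{1-\xi_\beta}{\xi_\beta}\le1-\frac1{\sqrt{2+2/\beta}},
\end{equation}
where $c_d$ is the mean distance between two independent uniform points of $\mathbb S^{d-1}$.

\item \emph{Domains of attraction.} Let $f_{in}$ be isotropic and $F(r):=f_{in}(B_r)$. Then $g(s)\rightharpoonup G_\beta$ as $s\to\infty$ if and only if $F>0$ on $(0,\infty)$ and
\begin{equation}\label{RV}
\lim_{r\to0}F(kr)/F(r)=k^\beta\quad\text{for all }k>0.
\end{equation}
In this case all the moments $M_k(g(s))$, $k\geq 0$, converge, and
\begin{equation}\label{law}
\lim_{t\to\infty}\frac{t\,n'(t)}{n(t)}=-\xi_\beta,\qquad\lim_{t\to\infty}\frac{t\,V'(t)}{V(t)}=1-\xi_\beta .
\end{equation}

\item \emph{Rate.} Assume that $f_{in}$ is isotropic and has near $0$ a density $c\,|v|^{\beta-d}(1+O(|v|^\theta))$, with $c,\theta>0$ and $\theta\neq1$. Then there are $C,C_1,C_2>0$ such that $n(t)\sim C_1t^{-\xi_\beta}$, $V(t)\sim C_2t^{1-\xi_\beta}$ and
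\[
\int(1+|y|)\,|g(s)-G_\beta|(dy)\le C\,s^{-\min(\theta,1)},\qquad s\ge1.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
Since $c_d\to\sqrt2$, \eqref{bounds} with $\beta=d$ proves the large dimension formula of \cite{KS}. For $\beta=d=3$ it gives $0.885<\xi_3<0.924$. The rate $1/s$ cannot be improved, because $f_{in}=G_d$ has $\theta=2$ and leads to $g(s)=D_{s/(s+1)}G_d$. Point (ii) is analogous to the theorem of G. Menon and R. Pego \cite{MP} on solvable coagulation equations.
\end{remark}

There is no scattering in \eqref{pure}, so it is not obvious that an anisotropic gas should forget its preferred directions. Our second result shows that it does, however strong the initial anisotropy is.

\begin{theorem}\label{thmEven}
Let $\alpha=1$ and $d\ge1$. Let $f_{in}$ be a bounded even function, continuous and positive at $0$. Then $g(s)\to G_d$ uniformly and in $L^1(\R^d)$, and \eqref{law} holds with $\beta=d$.
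\end{theorem}

By Galilean invariance the centre of symmetry may be any point. In particular, all nondegenerate Gaussians are covered. Our last result removes the threshold of \cite{BL1} for three-dimensional hard spheres.

\begin{theorem}\label{thmAlpha}
Let $d=3$ and let $Q^+$ be given by \eqref{gain}. For every $\alpha\in(0,1)$ there is a profile with a bounded, radially nonincreasing density and a finite third moment.
\end{theorem}

\subsection{Plan of the Paper}

Section \ref{secIso} contains the proof of Theorem \ref{thmIso}. We write the rescaled equation in integral form and show that its large time limits are eternal solutions. We then prove by contraction that there is only one isotropic eternal solution for each $\beta$. In Section \ref{secEven} we show that even eternal solutions with $\beta=d$ are isotropic, which gives Theorem \ref{thmEven}. Theorem \ref{thmAlpha} is proved in Section \ref{secAlpha}. Some classical facts are collected in the Appendix. The positive constants $c,C$ may change from line to line.

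\section{Proof of Theorem \ref{thmIso}}\label{secIso}

In this section and the next one, $\alpha=1$ and $f_{in}$ is even.

\subsection{Nonlinear Self-similar Variables}

For an even probability measure $g$, let
\begin{equation}\label{W}
W_g(v):=U_g(v)-U_g(0)=\int\Big(\frac{|v+w|+|v-w|}2-|w|\Big)g(dw).
\end{equation}
This function is even, convex and $1$-Lipschitz. Since $|v+w|+|v-w|\ge2\max(|v|,|w|)$,
\begin{equation}\label{Wbounds}
\int(|v|-|w|)_+\,g(dw)\le W_g(v)\le|v|.
\end{equation}

We take $s=V(t)$ as time variable, and set $h(s):=f(t)/n(t)$ and $\psi(s,v):=\Phi(t,v)-\Phi(t,0)$. Writing $\propto$ for equality up to normalization, we have
\begin{equation}\label{psi}
h(s)\propto e^{-\psi(s,\cdot)}f_{in},\qquad\psi(s,v)=\int_0^sW_{h(s')}(v)\,ds',
\end{equation}
while \eqref{mass} becomes
\begin{equation}\label{logn}
\frac{d}{ds}\log n=-\nu(h(s))=-\frac{\nu(g(s))}s .
\end{equation}
As $0\le\psi\le s|v|$, we have $h(s)\le Cf_{in}$ as long as $s$ stays bounded. If $V$ were bounded, \eqref{logn} would then bound $n$ from below, contradicting \eqref{clock}. Hence $s$ ranges over $[0,\infty)$.

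Finally, let $\Psi(s,y):=\psi(s,y/s)$. Since $W_{h(s)}(v)=W_{g(s)}(sv)/s$, we obtain $g(s)\propto e^{-\Psi(s,\cdot)}D_sf_{in}$ and
\begin{equation}\label{memory}
\Psi(s,y)=\int_0^1W_{g(as)}(ay)\,\frac{da}a .
\end{equation}
Replacing $D_sf_{in}$ by a pure power leads to the following notion.

\begin{definition}
An \emph{eternal solution of index $\beta$} is a measurable family $(g(s))_{s>0}$ of even probability densities such that $g(s,y)\propto|y|^{\beta-d}e^{-\Psi(s,y)}$, where $\Psi$ is given by \eqref{memory} and satisfies, for some $c>0$ independent of $s$,
\begin{equation}\label{coercive}
c|y|-1\le\Psi(s,y)\le|y|.
\end{equation}
\end{definition}

\subsection{Preliminary Results}

In this subsection $f_{in}$ is either isotropic and subject to \eqref{RV}, or as in Theorem \ref{thmEven}. In the second case we put $\beta=d$. We first check that $1/V$ is the right velocity scale.

\begin{lemma}\label{lemTight}
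For $s\ge1$, the bounds \eqref{coercive} hold and $g(s)(\{|y|>r\})\le Ce^{-cr}$.
\end{lemma}

\begin{proof}
The sets $K(s):=\{\psi(s,\cdot)\le1\}$ are convex and symmetric, and they decrease with $s$. By \eqref{Wbounds}, $K(1)$ is bounded. Let $R(s):=\max_{K(s)}|v|$. We claim that for $K=K(s)$, $s\ge1$,
\begin{equation}\label{doubling}
f_{in}(jK)\le Cj^{\beta+1}f_{in}(K/2),\qquad j\ge1.
\end{equation}
In the isotropic case $K$ is a ball, $F$ is bounded and positive, and $F(2r)\le2^{\beta+1}F(r)$ for small $r$. This gives \eqref{doubling}. In the other case, $f_{in}(jK)\le Cj^d|K|$. Moreover $f_{in}\ge f_{in}(0)/2$ on $\varepsilon K(1)$ for some $\varepsilon\in(0,1/2]$, so that $f_{in}(K/2)\ge c|K|$, and \eqref{doubling} follows again.

By convexity $\psi\ge j$ outside $jK$, for $j\ge1$. Therefore
\[
e^{-1}f_{in}(K/2)\le\int e^{-\psi}df_{in}\le\sum_{j\ge1}e^{1-j}f_{in}(jK)\le Cf_{in}(K/2).
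\]
Using also the tail of this series, we find a constant $c_1>0$ such that
\begin{equation}\label{hK}
h(s)\big(K(s)/2\big)\ge c_1,\qquad h(s)\big(\R^d\setminus jK(s)\big)\le Ce^{-j/2}.
\end{equation}

Let $|v|=3R(s)/4$. For $s'\ge s$, \eqref{Wbounds} and \eqref{hK} give $W_{h(s')}(v)\ge c_1R(s)/4$. By \eqref{psi},
\[
R\Big(s+\frac5{c_1R(s)}\Big)\le\frac34R(s).
\]
Set $s_0=1$ and $s_{k+1}=s_k+5/(c_1R(s_k))$. Summing a geometric series, we get $s_{k+1}\le1+20/(c_1R(s_k))$. Thus $sR(s)\le R(1)+20/c_1$ on each $[s_k,s_{k+1}]$. The lemma follows from $\psi(s,v)\ge|v|/R(s)-1$ and \eqref{hK}.
\end{proof}

\begin{proposition}\label{propComp}
Every sequence $k_j\to\infty$ has a subsequence for which there is an eternal solution $g_\infty$ of index $\beta$ with the following property. For each $s>0$, $\Psi(k_js,\cdot)\to\Psi_\infty(s,\cdot)$ locally uniformly, and $g(k_js)\rightharpoonup g_\infty(s)$ with convergence of the moments.
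\end{proposition}

\begin{proof}
The functions $\psi_j(s,v):=\psi(k_js,v/k_j)=\Psi(k_js,sv)$ vanish at $v=0$, and satisfy $|\nabla\psi_j|\le s$ and $0\le\partial_s\psi_j\le|v|$. Ascoli's theorem provides $\Psi_\infty$, which obeys \eqref{coercive}.

Under either assumption, $D_kf_{in}/f_{in}(B_{1/k})$ converges vaguely to a positive multiple of $|y|^{\beta-d}dy$ as $k\to\infty$. Together with the tail bound of Lemma \ref{lemTight}, this gives the convergence of $g(k_js)$, and of its moments, to $g_\infty(s)\propto|y|^{\beta-d}e^{-\Psi_\infty(s,y)}$. The integrand of \eqref{memory} is at most $|y|$, so this identity passes to the limit.
\end{proof}

\subsection{Uniqueness of the Isotropic Eternal Solution}

For isotropic probability measures, we write $g_1\preceq g_2$ if $g_1(B_r)\ge g_2(B_r)$ for all $r$. We shall use the distance
\[
\delta(g_1,g_2):=\inf\big\{\delta\ge0:\ g_1\preceq D_{e^\delta}g_2,\ g_2\preceq D_{e^\delta}g_1\big\}.
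\]
It is the uniform distance between the logarithms of the quantile functions of $|y|$, and is modelled on A.C. Thompson's metric for order preserving maps \cite{Th}.

Let $k(r,\rho)$ be the mean of $|r\omega-\rho\omega'|$ over $\omega,\omega'\in\mathbb S^{d-1}$. The function $k(\cdot,1)$ is even, convex and $1$-Lipschitz, so its right derivative $u$ is nondecreasing from $(0,\infty)$ to $[0,1]$. For an isotropic $g$ with no atom at $0$,
\begin{equation}\label{Wprime}
W_g'(r)=\int u(r/|w|)\,g(dw).
\end{equation}
Consequently,
\begin{equation}\label{order}
W_{D_kg}'(r)=W_g'(r/k),\qquad\text{and}\qquad g_1\preceq g_2\ \Longrightarrow\ W_{g_1}'\ge W_{g_2}'.
\end{equation}
If $g\propto|y|^{\beta-d}e^{-\Psi(|y|)}$ with $\Psi$ nondecreasing, the substitution $|w|=rx$ shows that
\begin{equation}\label{subhom}
r^{-\beta}W_g'(r)=c\int_0^\infty u(1/x)\,x^{\beta-1}e^{-\Psi(rx)}dx\quad\text{is nonincreasing in }r.
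\end{equation}

\begin{proposition}\label{propUniq}
For each $\beta>0$ there is exactly one isotropic eternal solution of index $\beta$. It does not depend on $s$.
\end{proposition}

\begin{proof}
Let $g_1,g_2$ be two such solutions. By \eqref{coercive}, the quantile of order $p$ of $|y|$ under $g_i(s)$ is comparable to $p^{1/\beta}$ for $p\le1/2$, and to $|\log(1-p)|$ for $p\ge1/2$, uniformly in $s$. Hence
\[
\delta:=\sup_{s>0}\delta(g_1(s),g_2(s))<\infty .
\]
By \eqref{memory}, $\Psi_i'(s,r)=\int_0^1W'_{g_i(as)}(ar)\,da$. Thus \eqref{order} gives $\Psi_1'(s,r)\ge\Psi_2'(s,e^{-\delta}r)$, and \eqref{subhom} shows that $r^{-\beta}\Psi_2'(s,r)$ is nonincreasing. Put $\delta':=\beta\delta/(\beta+1)$, so that $\beta(\delta-\delta')=\delta'$. Then
\[
\Psi_1'(s,r)\ge\Psi_2'(s,e^{-\delta}r)\ge e^{-\delta'}\,\Psi_2'(s,e^{-\delta'}r).
\]
This says that $\Psi_1(s,r)-\Psi_2(s,e^{-\delta'}r)$ is nondecreasing. In other words, the ratio of the densities of $g_1(s)$ and $D_{e^{\delta'}}g_2(s)$ is radially nonincreasing. By Lemma \ref{lemCheb}, $g_1(s)\preceq D_{e^{\delta'}}g_2(s)$. Exchanging the two solutions, we get $\delta\le\beta\delta/(\beta+1)$, that is $\delta=0$.

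Existence follows from Proposition \ref{propComp} applied to $f_{in}=|v|^{\beta-d}\mathbf 1_{B_1}$. Finally, if $g(s)$ is eternal then so is $g(ks)$ for every $k>0$, and uniqueness shows that $g$ is constant.
\end{proof}

\subsection{Profiles and Decay Law}\label{subLaw}

\emph{Proof of point (i).} Let $G_\beta\propto|y|^{\beta-d}e^{-\Psi_\beta}$ be given by Proposition \ref{propUniq}. For a constant family, \eqref{memory} means $r\Psi_\beta'=W_{G_\beta}$. Hence $\nabla\cdot(yG_\beta)=(\beta-W_{G_\beta})G_\beta$. Integrating gives $\beta=\nu(G_\beta)-M_1(G_\beta)$, and \eqref{profile} follows.

Conversely, let $G$ be an isotropic profile and $\beta:=\nu(G)-M_1(G)$. Away from $0$, \eqref{profile} is a linear differential equation in $r$. Its solutions are $c|y|^{\beta-d}e^{-\Psi}$, where $\Psi(y)=\int_0^1W_G(ay)\,da/a$. We have $c>0$ because $G\neq\delta_0$, and then $\beta>0$ because $G$ is finite. Testing \eqref{profile} with cut-off functions which shrink to the origin gives $\beta\,G(\{0\})=0$. The function $\Psi$ is radial, convex and nonconstant, so it satisfies \eqref{coercive}. Thus $G$ is an eternal solution, and $G=G_\beta$.

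We turn to \eqref{bounds}, whose middle term is $\beta/\nu=1-M_1/\nu$. The function $k$ is convex, symmetric and homogeneous of degree one. Hence $k(r,\rho)\ge c_d(r+\rho)/2$, which gives $\nu\ge c_dM_1$. Next, integrations by parts show that $\int r\Psi_\beta'\,G_\beta=\beta$ and $\int r^2\Psi_\beta'\,G_\beta=(\beta+1)M_1$. Lemma \ref{lemCheb}, applied to $r$ and $\Psi_\beta'$ under the probability $rG_\beta/M_1$, yields $\beta M_2\le(\beta+1)M_1^2$. Therefore $\nu\le\sqrt{2M_2}\le\sqrt{2+2/\beta}\,M_1$.

\medskip
\emph{Proof of point (ii).} Under \eqref{RV}, the convergence follows from Propositions \ref{propComp} and \ref{propUniq}. By \eqref{logn},
\begin{equation}\label{Vn}
\frac d{dt}\Big(\frac Vn\Big)=1+\nu(g(V(t)))\longrightarrow1+\nu(G_\beta).
\end{equation}
Hence $tV'/V=tn/V\to1-\xi_\beta$ and $tn'/n=-\nu(g)\,tn/V\to-\xi_\beta$.

Conversely, assume that $g(s)\rightharpoonup G_\beta$, which forces $F>0$. The integrand of \eqref{W} is bounded and continuous in $w$, so \eqref{memory} gives $\Psi(s,\cdot)\to\Psi_\beta$. This convergence is locally uniform, since the functions are $1$-Lipschitz. Then
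\[
\frac{F(k/s)}{F(1/s)}=\frac{\int_{B_k}e^{\Psi(s,\cdot)}dg(s)}{\int_{B_1}e^{\Psi(s,\cdot)}dg(s)}\longrightarrow k^\beta .
\]

\subsection{Rate of Convergence}

We prove point (iii) by trapping the solution between two copies of the self-similar one, taken at nearby times. Write $G=G_\beta$, and let $\hat g(s)\propto|y|^{\beta-d}e^{-\Psi(s,y)}$ be a probability density.

By Lemma \ref{lemTight} and the assumption on $f_{in}$, there is $r_0>0$ such that, for large $s$,
\begin{equation}\label{ghat}
|g-\hat g|\le Cs^{-\theta}(1+|y|^\theta)\,\hat g\ \text{ on }B_{r_0s},\qquad\int_{|y|>r_0s}(1+|y|)\,d(g+\hat g)\le Ce^{-cs}.
\end{equation}
We insert this in \eqref{Wprime}. As $u(r/|y|)$ is nonincreasing in $|y|$, Lemma \ref{lemCheb} gives
\[
\int u(r/|y|)\,|y|^\theta\hat g\,dy\le M_\theta(\hat g)\,W_{\hat g}'(r).
\]
For $|y|\ge1$ we also have $u(r/|y|)\le u(r)\le W'_{\hat g}(r)/\hat g(B_1)$. Hence there is $s_0\geq 1$ such that
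\begin{equation}\label{relative}
|W_{g(s)}'-W'_{\hat g(s)}|\le\varepsilon(s)\,W'_{\hat g(s)},\qquad\varepsilon(s):=Cs^{-\theta}<1,\quad s\ge s_0.
\end{equation}

Now compare
\[
w(s,r):=\psi'(s,r)=\int_0^sW'_{h(s')}(r)\,ds'\quad\text{and}\quad w_*(\sigma,r):=\sigma\Psi_\beta'(\sigma r)=\int_0^\sigma W_G'(\sigma'r)\,d\sigma'.
\]
Let $\sigma_-(s)$ be the largest number, and $\sigma_+(s)$ the smallest, such that
\begin{equation}\label{trap}
w_*(\sigma_-(s),\cdot)\le w(s,\cdot)\le w_*(\sigma_+(s),\cdot).
\end{equation}
These numbers are positive and finite. Indeed, for bounded $s'$, both $h(s')$ and $G$ are comparable to $|v|^{\beta-d}$ on a fixed small ball. By monotonicity of $u$, the integral \eqref{Wprime} is comparable to the contribution of this ball. So $w(s,\cdot)$ is comparable to $W_G'$. On the other hand, $w_*(\sigma,\cdot)\le\sigma W_G'$ for $\sigma\le1$, and $w_*(\sigma,\cdot)\ge(\sigma-1)W_G'$ for $\sigma\ge1$. Note also that $\sigma_-\le\sigma_+$ and that both are nondecreasing.

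By \eqref{trap} and Lemma \ref{lemCheb}, $D_{s/\sigma_+}G\preceq\hat g(s)\preceq D_{s/\sigma_-}G$. With \eqref{order} and \eqref{relative}, this gives
\begin{equation}\label{ws}
(1-\varepsilon)\,W_G'(\sigma_-r)\le\partial_sw(s,r)\le(1+\varepsilon)\,W_G'(\sigma_+r),\qquad s\geq s_0.
\end{equation}
Moreover, by \eqref{subhom},
\[
W_G'(\sigma r)\le W_G'(\sigma'r)\le(\sigma'/\sigma)^\beta\,W_G'(\sigma r)\quad\text{for }\sigma\le\sigma'.
\]
Integrating \eqref{ws} over $[s,s+\tau]$, we deduce that
\begin{align*}
\sigma_+(s+\tau)&\le\sigma_+(s)+\tau(1+\varepsilon(s))\big(\sigma_+(s+\tau)/\sigma_+(s)\big)^\beta,\\
\sigma_-(s+\tau)&\ge\sigma_-(s)+\tau(1-\varepsilon(s))\big(1+\tau/\sigma_-(s)\big)^{-\beta}.
\end{align*}
Thus $\sigma_+$ is locally Lipschitz with $\sigma_+'\le1+\varepsilon$, and the monotone function $\sigma_-$ satisfies $\sigma_-'\ge1-\varepsilon$ almost everywhere. Setting $\theta':=\min(\theta,1)$, we obtain $\sigma_\pm(s)/s=1+O(s^{-\theta'})$.

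Integrating \eqref{trap} in $r$ now gives $|\Psi(s,y)-\Psi_\beta(y)|\le Cs^{-\theta'}|y|$. Together with \eqref{coercive} and \eqref{ghat}, this proves the estimate on $g(s)-G$. In particular $\nu(g(s))=\nu(G)+O(s^{-\theta'})$, so that $s^{\nu(G)}n$ has a positive limit by \eqref{logn}. The equivalents of $n$ and $V$ then follow from \eqref{Vn}. \qed

\section{Proof of Theorem \ref{thmEven}}\label{secEven}

For $d=1$, even and isotropic mean the same thing. For $d\ge2$ the missing ingredient is the following rigidity property.

\begin{proposition}\label{propSym}
Let $d\ge2$. Every eternal solution of index $d$ is isotropic.
\end{proposition}

We measure anisotropy by the position of the midpoints of chords, as in Steiner symmetrization. The slicing of an interaction into intervals is used for stationary aggregation equations by J.A. Carrillo, S. Hittmeir, B. Volzone and Y. Yao \cite{CHVY}. Here no energy is available, and we pair opposite chords instead.

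Fix an eternal solution of index $d$. By \eqref{coercive}, uniformly in $s$ and in the unit vector $e$,
\begin{equation}\label{gbounds}
c\,e^{-|y|}\le g(s,y)\le Ce^{-c|y|},\qquad 0\le\partial_e^2W_{g(s)}(y)\le\int\frac{g(s,w)}{|y-w|}\,dw\le\frac C{1+|y|}.
\end{equation}

\subsection{Midpoints of Chords}

Let $\varphi$ be even and convex, with $\varphi\to\infty$ at infinity. A \emph{chord} of $\varphi$ is a nonempty interval
\[
\{t\in\R:\varphi(z+te)<\lambda\}=(p-L,p+L),\qquad|e|=1,\quad z\perp e.
\]
We write $\varphi\in\mathcal C_m$ if $|p|\le m|z|$ for every chord. This is equivalent to
\begin{equation}\label{cone}
\varphi(z+(a+x)e)\ge\varphi(z+(a-x)e)\quad\text{whenever }|e|=1,\ z\perp e,\ x>0,\ a\ge m|z|.
\end{equation}
Indeed, if \eqref{cone} fails, the chord of level $\lambda=\varphi(z+(a-x)e)$ has $p>a$. Conversely, if a chord has $p>m|z|$, then \eqref{cone} fails for $x=L$ and $a$ slightly below $p$. The case $p<-m|z|$ follows by changing $e$ into $-e$.

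Condition \eqref{cone} is stable under dilations and positive superpositions. A function of $\mathcal C_0$ is invariant under every reflection, so it is radial.

\begin{lemma}\label{lemFinite}
There is $m<\infty$ such that $\Psi(s,\cdot)\in\mathcal C_m$ for all $s>0$.
\end{lemma}

\begin{proof}
Let $\phi(y):=\min(|y|^2,|y|)$. By \eqref{Wbounds} and \eqref{gbounds}, $W_{g(s)}\le C\phi$. The integrand of \eqref{W} is nonnegative and $g(s)\ge c\,\mathbf 1_{B_1}$, so $W_{g(s)}$ is bounded below by a multiple of the function $W$ of the uniform law on $B_1$. That function is radial and convex, with a continuous positive Laplacian. Hence $W_{g(s)}\ge c\,\phi$.

Since $a^2\phi(y)\le\phi(ay)\le a\phi(y)$ for $a\le1$, \eqref{memory} gives $c\,\phi\le\Psi\le C\phi$. Each nonempty set $\{\Psi(s,\cdot)<\lambda\}$ therefore lies between two centred balls, whose radii have a ratio at most $N$, with $N$ independent of $s$ and $\lambda$.

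Let $\|\cdot\|$ be the norm having this set as open unit ball, so that $\|z\|/\|e\|\le N|z|$. The two ends of a chord satisfy $\|z+(p\pm L)e\|=1$. By the triangle inequality,
\[
2\min(|p|,L)=\big|\,|p+L|-|p-L|\,\big|\le2N|z|.
\]
The chord also contains a minimizer $t_0$ of $\|z+te\|$, and $|t_0|\,\|e\|\le2\|z\|$. So either $|p|\le N|z|$, or $|p|\le L+|t_0|\le3N|z|$.
\end{proof}

\subsection{Strict Gain of Isotropy}

\begin{lemma}\label{lemGain}
For each $m>0$ there is $m'\in(0,m)$, independent of $s$, such that $\Psi(s,\cdot)\in\mathcal C_m$ implies $W_{g(s)}\in\mathcal C_{m'}$.
\end{lemma}

\begin{proof}
Write $g=g(s)$. Fix $e$, $z\perp e$ and $x>0$. We may assume $z\ne0$, since otherwise \eqref{cone} holds for every even convex function. Set
\[
\Delta(a):=W_g(z+(a+x)e)-W_g(z+(a-x)e).
\]
From $|\nabla W_g|\le1$ and \eqref{gbounds} we get
\begin{equation}\label{Dprime}
0\le\Delta'(a)\le\frac{Cx}{1+x+|z|},\qquad a\in\R.
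\end{equation}
It is thus enough to prove that
\begin{equation}\label{Dlower}
\Delta(m|z|)\ge c(m)\,\frac{x\,|z|}{1+x+|z|}.
\end{equation}
Indeed, \eqref{Dprime} then gives $\Delta(a)\ge0$ for all $a\ge(m-c(m)/C)|z|$.

\medskip
\emph{Step 1: slicing.} For $z'\perp e$ and $\lambda>0$, let $(p-L,p+L)=\{t:g(z'+te)>\lambda\}$ whenever this set is nonempty. It is a chord of $\Psi(s,\cdot)$, so $|p|\le m|z'|$. Define
\begin{align*}
\Sigma(b,\rho,\ell)&:=\sqrt{(b+\ell)^2+\rho^2}+\sqrt{(b-\ell)^2+\rho^2},\\
A(b,\rho,\ell)&:=\sqrt{(b+\ell)^2+\rho^2}-\sqrt{(b-\ell)^2+\rho^2}=\frac{4b\ell}{\Sigma(b,\rho,\ell)}.
\end{align*}
The function $\Sigma$ is homogeneous of degree one, nondecreasing in $\rho\geq0$, and even and convex in $\ell$. The function $A$ is odd in $b$ and in $\ell$, and nondecreasing in $b$ when $\ell>0$.

Write $g=\int_0^\infty\mathbf 1_{\{g>\lambda\}}d\lambda$. The contribution of one chord to $\Delta(a)$ is
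\[
\int_{x-L}^{x+L}A(a-p,|z-z'|,\ell)\,d\ell,
\]
and by oddness in $\ell$ the lower limit can be replaced by $|x-L|$. Since $g$ is even, changing $z'$ into $-z'$ changes $(p,L)$ into $(-p,L)$. With $\rho_\pm:=|z\pm z'|$, we obtain
\begin{equation}\label{paired}
2\Delta(a)=\iint\!\int_{|x-L|}^{x+L}P\,d\ell\,d\lambda\,dz',\qquad P:=A(a-p,\rho_-,\ell)+A(a+p,\rho_+,\ell).
\end{equation}

\emph{Step 2: $P\ge0$ when $a=m|z|$.} By symmetry we may assume $p\ge0$. If $p\le a$, the first term of $P$ is nonnegative, and
\begin{equation}\label{case1}
P\ge A(a,\rho_+,\ell)\ge\frac{2a\ell}{a+\ell+\rho_+}.
\end{equation}
If $p>a$, then $m|z|<p\le m|z'|$, and therefore
\[
\kappa:=\frac{p+a}{p-a}\ge\frac{|z'|+|z|}{|z'|-|z|}\ge\frac{\rho_+}{\rho_-}.
\]
Put $b:=p+a$ and $\Sigma(\ell):=\Sigma(b,\rho_+,\ell)$. By homogeneity,
\[
A(p-a,\rho_-,\ell)=\frac{4b\ell}{\Sigma(b,\kappa\rho_-,\kappa\ell)}\le\frac{4b\ell}{\Sigma(\kappa\ell)},
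\qquad\text{so}\qquad
P\ge4b\ell\Big(\frac1{\Sigma(\ell)}-\frac1{\Sigma(\kappa\ell)}\Big)\ge0.
\]
Suppose in addition that $\ell\ge\Sigma(0)$. Then $2\ell\le\Sigma(\ell)\le3\ell$, and by convexity
\[
\Sigma(\kappa\ell)\ge\Sigma(\ell)+(\kappa-1)\big(\Sigma(\ell)-\Sigma(0)\big)\ge\frac{\kappa+1}2\,\Sigma(\ell).
\]
In this situation we have the stronger bound
\begin{equation}\label{case2}
P\ge\frac{4b}3\,\frac{\kappa-1}{\kappa+1}=\frac{4ab}{3p}\ge a.
\end{equation}

\emph{Step 3: long chords.} Let $L_0:=4(1+m)$. In \eqref{paired} we keep only the chords with $|z'|\le1$ and $L\ge L_0$. By the lower bound in \eqref{gbounds}, they form a set of pairs $(z',\lambda)$ of measure at least $c(m)>0$. We also restrict $\ell$ to $[\max(x,L),x+L]$, an interval of length $\min(x,L)$.

If $p\le a$, then \eqref{case1} and $L\ge1$ give
\[
\int P\,d\ell\ge\frac{2axL}{a+x+L+|z|+1}\ge\frac{ax}{(1+m)(1+x+|z|)}.
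\]
If $p>a$, then $b\le2m$ and $\rho_+\le2$, so that $\Sigma(0)\le L_0\le\ell$. By \eqref{case2}, $\int P\,d\ell\ge a\min(x,1)$, which is at least the previous bound. As $a=m|z|$, this proves \eqref{Dlower}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propSym}]
By Lemma \ref{lemFinite}, there is a smallest $m\ge0$ such that $\Psi(s,\cdot)\in\mathcal C_m$ for all $s$. If $m>0$, Lemma \ref{lemGain} puts every $W_{g(s)}$ in $\mathcal C_{m'}$, with $m'<m$. By \eqref{memory} and \eqref{cone}, every $\Psi(s,\cdot)$ then belongs to $\mathcal C_{m'}$, a contradiction. Hence $m=0$.
\end{proof}

We can now prove Theorem \ref{thmEven}. By Propositions \ref{propSym} and \ref{propUniq}, the only possible limit in Proposition \ref{propComp} is $G_d$. Thus $\Psi(s,\cdot)\to\Psi_d$ locally uniformly. Since $g(s,y)\propto f_{in}(y/s)\,e^{-\Psi(s,y)}$, with $f_{in}$ bounded and continuous at $0$, the bound \eqref{coercive} gives uniform and $L^1$ convergence. The law \eqref{law} follows from \eqref{Vn} as before. \qed

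\section{Proof of Theorem \ref{thmAlpha}}\label{secAlpha}

Let $d=3$ and $0<\alpha<1$. The drift in \eqref{profile} has a fixed coefficient, so we can integrate the equation along rays. We do this first in a ball, and then let its radius grow.

\subsection{A Truncated Problem}

Let $R\ge1$ and $\Lambda\geq1$. Denote by $\mathcal K$ the set of radially nonincreasing probability densities which vanish outside $B_R$ and are bounded by $\Lambda$. It is convex, and compact in $L^1$ by Helly's theorem. For $g\in\mathcal K$ and $\kappa>0$, put $S:=(1-\alpha)Q^+(g,g)$ and
\[
H_\kappa(y):=\mathbf 1_{\{|y|<R\}}\int_0^1a^{\kappa-1}\exp\Big(-\int_a^1W_g(by)\,\frac{db}b\Big)S(ay)\,da.
\]
By Lemma \ref{lemQ}, $S$ is continuous and radially nonincreasing, with $S(0)=(1-\alpha)M_{-1}(g)^2/(2\pi)>0$. Hence $H_\kappa$ is radially nonincreasing, is bounded by $S(0)/\kappa$, and solves
\begin{equation}\label{ray}
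rH_\kappa'+(\kappa+W_g)H_\kappa=S,\qquad0<r<R.
\end{equation}
As $\kappa$ runs over $(0,\infty)$, the mass of $H_\kappa$ decreases strictly and continuously from $\infty$ to $0$. We choose $\kappa$ so that this mass is $1$, and set $\mathcal Tg:=H_\kappa$.

\begin{lemma}\label{lemSup}
There is an absolute constant $C$ such that
\[
\|\mathcal Tg\|_\infty\le C\Big(1+\|g\|_\infty^{2/3}+\big(M_1(g)\,\|g\|_\infty\big)^{1/2}\Big).
\]
\end{lemma}

\begin{proof}
We have $1/M_1(g)\le M_{-1}(g)\le C\|g\|_\infty^{1/3}$. If $\kappa\ge1$, then $S(0)/\kappa\le C\|g\|_\infty^{2/3}$ and we are done.

Assume $\kappa\le1$, and let $\varepsilon^2:=M_{-1}(g)/(4\pi\|g\|_\infty)$. The ball $B_\varepsilon$ contributes at most half of $M_{-1}(g)$. Keeping only the speeds $p,q\ge\varepsilon$ in \eqref{Qformula}, we get $S\ge S(0)/4$ on $B_\varepsilon$. For $|y|<1$, \eqref{Wbounds} then gives
\[
H_\kappa(y)\ge\frac{S(0)}{4e}\int_0^{\min(1,\varepsilon)}a^{\kappa-1}da\ge\frac{\min(1,\varepsilon)}{4e}\,\frac{S(0)}\kappa .
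\]
Since $H_\kappa$ has mass $1$, we conclude that $S(0)/\kappa\le C(1+1/\varepsilon)$, as required.
\end{proof}

As $M_1(g)\le R$, the map $\mathcal T$ sends $\mathcal K$ into itself when $\Lambda$ is large enough. It is also continuous. Indeed, if $g_j\to g$ in $\mathcal K$, then $(g_j-g)/|y|\to0$ in $L^1$, so that $S_j\to S$ and $W_{g_j}/|y|\to W_g/|y|$ uniformly. For each fixed $\kappa$ the functions $H_\kappa$ converge, and the strict monotonicity of their masses gives $\kappa_j\to\kappa$. Schauder's theorem now provides a fixed point $G=G^R$.

\subsection{Removal of the Truncation}

By \eqref{ray}, the fixed point satisfies in $\mathcal D'(\R^3)$
\begin{equation}\label{truncated}
\nabla\cdot(yG)+(U_G-\lambda)G+J\,\varsigma_R=(1-\alpha)Q^+(G,G).
\end{equation}
Here $\lambda:=3+M_1(G)-\kappa$, $J:=4\pi R^3G(R^-)\ge0$, and $\varsigma_R$ is the uniform probability on $\partial B_R$. We test \eqref{truncated} with $1$ and $|y|^2$, and use that elastic collisions preserve mass and energy. This gives
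\begin{equation}\label{balance}
\lambda=\alpha\,\nu(G)+J,\qquad\alpha\,\Gamma+J(R^2-M_2)=2M_2,
\end{equation}
where, with $\rho:=\sqrt{M_2}\le R$,
\[
\Gamma:=\int\big(|y|^2-\rho^2\big)\big(U_G(y)-U_G(\rho)\big)\,G\,dy .
\]

We claim that $\Gamma\ge cM_3$ for an absolute constant $c$. The integrand is nonnegative. By Markov's inequality, $G(B_{2\rho})\ge3/4$. In dimension $3$ one has $k(x,1)=1+x^2/3$ for $x\le1$, so \eqref{Wprime} gives $U_G'\ge1/8$ on $[\rho/2,\infty)$. The integrand is therefore at least $c|y|^3G$ for $|y|\ge2\rho$, and at least $c\rho^3G$ for $|y|\le\rho/2$. Since $G$ is nonincreasing, $G(B_{\rho/2})\ge4^{-3}G(B_{2\rho})$. Thus
\[
\Gamma\ge c\,\Big(\rho^3+\int_{|y|\ge2\rho}|y|^3G\,dy\Big)\ge cM_3.
\]

By \eqref{balance}, $c\,\alpha M_3\le2M_2\le2M_3^{2/3}$. Hence $M_3\le C\alpha^{-3}$ for every $R$, and $J\to0$ as $R\to\infty$. Lemma \ref{lemSup} with $g=\mathcal Tg=G^R$ then bounds $\|G^R\|_\infty$ independently of $R$. By Helly's theorem, a sequence $G^{R_j}$ with $R_j\to\infty$ converges in $L^1((1+|y|^2)\,dy)$. Its limit is a bounded, radially nonincreasing probability density with a finite third moment. Passing to the limit in \eqref{truncated}, with the help of \eqref{gain} and \eqref{balance}, we obtain \eqref{profile}. \qed

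\section*{Summary and Perspectives}

Using the time integral of the density as a dilation factor, we have proved the scaling hypothesis for the Boltzmann equation of ballistic annihilation in every dimension. Isotropic data select their profile and their decay exponent through their behaviour at zero velocity. Centrally symmetric data which are bounded, and continuous and positive at their centre, all share one isotropic profile. In the same variables, three-dimensional profiles exist for every annihilation probability.

Two questions are not answered here. The first is the case $\alpha=1$ without a centre of symmetry: the limiting velocity is then unknown, and the pairing of chords in Lemma \ref{lemGain} is not available. The second is the uniqueness and stability of the profiles of Theorem \ref{thmAlpha}, between the nearly elastic regime of \cite{BL2,ABL} and $\alpha=1$.

\appendix
\section{Some Classical Results}

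The first statement is Chebyshev's association inequality, with its usual consequence for monotone likelihood ratios.

\begin{lemma}\label{lemCheb}
Let $g$ be a probability measure, and let $\varphi_1,\varphi_2\geq0$ be integrable monotone functions of $|y|$. Then $\int\varphi_1\varphi_2\,dg\ge\int\varphi_1\,dg\int\varphi_2\,dg$ if they vary in the same direction, and the reverse inequality holds otherwise. In particular, if $g_1,g_2$ are isotropic probability measures and $dg_1/dg_2$ is radially nonincreasing, then $g_1\preceq g_2$.
\end{lemma}

\begin{proof}
Integrate $(\varphi_1(y)-\varphi_1(y'))(\varphi_2(y)-\varphi_2(y'))$ against $g\otimes g$. For the last assertion, take $g=g_2$, $\varphi_1=dg_1/dg_2$ and $\varphi_2=\mathbf 1_{B_r}$.
\end{proof}

The second is the well-known form of the gain term for isotropic hard spheres. We include the computation in order to fix the constant.

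\begin{lemma}\label{lemQ}
Let $g$ be an isotropic probability density on $\R^3$ with $M_1(g)$ and $M_{-1}(g)$ finite. Write $p=|v|$, $q=|w|$ and $r_*=(p^2+q^2-r^2)_+^{1/2}$. Then, for $|y|=r>0$,
\begin{equation}\label{Qformula}
Q^+(g,g)(y)=\frac1{2\pi}\iint\frac{\min(p,q,r,r_*)}{p\,q\,r}\,g(v)g(w)\,dv\,dw.
\end{equation}
This function is continuous and nonincreasing in $r$, and tends to $M_{-1}(g)^2/(2\pi)$ as $r\to0$.
\end{lemma}

\begin{proof}
Fix $p$ and $q$. The cosine $\chi$ of the angle between $v$ and $w$ is uniform on $[-1,1]$. In \eqref{gain}, given $v$ and $w$, the squared outgoing speed $r^2$ is uniform on an interval of centre $(p^2+q^2)/2$ and of length $|v-w|\,|v+w|$. A value $r^2\le p^2+q^2$ lies in this interval if and only if $pq|\chi|\le rr_*$. With the weight $|v-w|$, the density of $r^2$ is therefore
\[
\frac12\int_{|\chi|\le\min(1,\,rr_*/pq)}\frac{d\chi}{\sqrt{p^2+q^2+2pq\chi}}=\frac{\min(p,q,r,r_*)}{pq},
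\]
where we used $r^2+r_*^2=p^2+q^2$. The volume of a spherical shell is $2\pi r\,d(r^2)$, which gives \eqref{Qformula}. The other assertions hold because $\min(p,q,r,r_*)/r$ is continuous, nonincreasing, and equal to $1$ for small $r$.
\end{proof}

\end{document}
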